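\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\B}{\operatorname{B}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\Prob}{\operatorname{Prob}}
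\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\off}{\operatorname{o}}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qc}{\preccurlyeq}

\begin{document}

\begin{center}
{\LARGE\bf\boldmath Classification of the von Neumann algebras\\[0.5ex] of the Higman--Thompson groups $T_n$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We show that the Higman--Thompson groups $T_n$, $n \geq 2$, of piecewise linear homeomorphisms of the circle have pairwise nonisomorphic II$_1$ factors. For the larger family $T_{n,r}$, both $n$ and $\gcd(n-1,r)$ are invariants of $L(T_{n,r})$ up to stable isomorphism. The proof has two parts. A relative solidity theorem makes the subalgebra of elements supported in an arc canonical up to intertwining. The group $\Z/(n-1)\Z$ is then recovered from the ways in which this subalgebra can be unitarily conjugated into itself.
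\end{abstract}

\section{Introduction and statement of the main result}

Given a natural family of countable groups with infinite conjugacy classes (icc), one would like to know which of the II$_1$ factors $L(G)$ are isomorphic. The answer depends very much on the family. All amenable icc groups give the same factor (\cite{Co76}) and, by the recent preprint \cite{OA26a}, so do all nonabelian free groups. In the other direction, Popa's deformation/rigidity theory has produced groups that can be reconstructed from their factor (\cite{IPV13}), and such a reconstruction is obtained in \cite{OA26b} for property~(T) lattices in characteristic zero.

This article solves the isomorphism problem for the factors of the Higman--Thompson groups $T_n$. For integers $n \geq 2$ and $r \geq 1$, the group $T_{n,r}$ consists of the orientation preserving homeomorphisms of $\R/r\Z$ that preserve $\Z[1/n]/r\Z$ and are piecewise linear, with finitely many breakpoints, all in $\Z[1/n]/r\Z$, and with slopes in $n^\Z$. One writes $T_n = T_{n,1}$, so that $T_2$ is Thompson's group $T$. These finitely presented groups were defined by Brown in \cite{Br87} as subgroups of Higman's groups $V_{n,r}$ (\cite{Hi74}). Obstructions to isomorphisms between the groups $T_{n,r}$ can be found in \cite{Li08,GLU25}. In particular, the group $T_{n,r}$ determines $n$.

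Several structural properties of the factors $L(T_n)$ are known. They do not have property Gamma (\cite{HO17} for $n=2$ and \cite{BZ22} in general), whereas the factor of Thompson's group $F$ is McDuff (\cite{Jo98}). In \cite{DSK23}, the Gaussian deformation associated with Farley's cocycle (\cite{Fa03}) is used to show that $L(T_n)$ is prime. These properties hold for all $n$ and, as far as we know, no two of the factors $L(T_n)$ have been distinguished so far.

Recall that II$_1$ factors $M$ and $N$ are \emph{stably isomorphic} if $M \ovt \B(\ell^2) \cong N \ovt \B(\ell^2)$.

\begin{mainthm}\label{thm.A}
Let $n,n' \geq 2$ and $r,r' \geq 1$. If $L(T_{n,r})$ and $L(T_{n',r'})$ are stably isomorphic, then
$$n = n' \qquad\text{and}\qquad \gcd(n-1,r) = \gcd(n-1,r') \; .$$
In particular, $L(T_n) \cong L(T_{n'})$ if and only if $n = n'$.
\end{mainthm}

The pair $(n,\gcd(n-1,r))$ is also the complete isomorphism invariant of the groups $V_{n,r}$ (\cite{Hi74,Pa11}). We do not address the converse of Theorem \ref{thm.A} for general $r,r'$, and we do not compute the fundamental group of $L(T_{n,r})$.

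Put $G = T_{n,r}$ and, for an arc $I$ of the circle, let $G_I$ be the subgroup of elements supported in $I$. The main technical step is Theorem \ref{thm.solid}: \emph{the relative commutant of every nonamenable subalgebra of $L(G)$ intertwines into $L(G_I)$}, in the sense of \cite{Po06}. This is a relative version of Ozawa's solidity (\cite{Oz04}). It applies to the subalgebras $L(G_I)$ themselves because $F$ is nonamenable, as was recently proved in \cite{OA26c} (see also \cite{KL26,Ju26}).

As in \cite{DSK23}, we use the Gaussian deformation of \cite{PS12,Si11}. Farley's cocycle takes values in a permutation representation with nonamenable stabilizers, so that Popa's spectral gap argument (\cite{Po08}) only gives amenability relative to these stabilizers. To go further, we keep track of where on the circle the deformation acts. This produces a random finite subset of the circle, a spectral sample as in the theory of noise sensitivity (\cite{BKS99}). We make this set as dense as possible and complete it to a random tiling of the circle. The group acts freely on tilings, and this yields a hypertrace. The argument needs neither exactness nor weak amenability. The latter fails for these groups by \cite{Fu26}.

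It follows that a stable isomorphism matches the subalgebras $L(G_I)$ of the two groups up to mutual intertwining. This is much weaker than unitary conjugacy, since every arc can be moved into every other arc. In Section \ref{sec.emb}, we construct an invariant that survives mutual intertwining. For abelian subalgebras that equal their relative bicommutant, an invariant with this property appears in \cite[Theorem 3.3]{MV14}, and our Lemma \ref{lem.inner} uses the bicommutant property in the same way as \cite[Lemma 2.5]{MV14}. Our subalgebras are factors, and we compare embeddings between them as in the theory of sectors (\cite{Lo90}).

The invariant can be described as follows. Up to $G_I$, there are exactly $n-1$ ways to move $I$ into its own interior by an element of $G$. Under composition they form the group $\Z/(n-1)\Z$. We show that arbitrary unitaries of $L(G)$ give no other ways to conjugate $L(G_I)$ into itself than group elements do, and that this cyclic group can be transported along a mutual intertwining. This gives $n=n'$. Moving two small arcs with a single unitary, one can reverse their order inside $I$ by going around the circle. This singles out the subgroup generated by $r$ and gives the second invariant.

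\section{Preliminaries}\label{sec.pre}

All von Neumann algebras have separable predual. A \emph{homomorphism} between von Neumann algebras is a normal unital $*$-homomorphism. We write $(u_g)_{g \in G}$ for the canonical unitaries of $L(G)$, $\tau$ for its trace and $E_B$ for the trace preserving conditional expectation onto a subalgebra $B$.

We fix $n \geq 2$ and $r \geq 1$ and write $G = T_{n,r}$, $X = \R/r\Z$ and $D = \Z[1/n]/r\Z$.

\subsection{Arcs and their subgroups}\label{subsec.arcs}

An \emph{arc} is a positively oriented closed interval $I = [a,b] \subset X$ with distinct endpoints $a,b \in D$. Its length is $|I|$ and its complementary arc is $I^c = [b,a]$. We denote by $G_I$ the group of all $g \in G$ that are the identity on $I^c$.

An increasing homeomorphism between two arcs, or compact intervals with endpoints in $\Z[1/n]$, is called \emph{$n$-adic} if it is piecewise linear with slopes in $n^\Z$ and has finitely many breakpoints, all in $\Z[1/n]$. We identify $\Z[1/n]/(n-1)\Z[1/n]$ with $\Z/(n-1)\Z$, so that we can speak of lengths modulo $n-1$. Every class modulo $n-1$ is dense in $\R$.

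\begin{lemma}[{\cite[Theorem A4.1]{BS16}}]\label{lem.BS}
There is an $n$-adic homeomorphism of $I$ onto $J$ if and only if $|I|$ and $|J|$ are equal modulo $n-1$.
\end{lemma}

Applying the lemma to $I^c$ and $J^c$, we see that every $n$-adic homeomorphism between arcs extends to an element of $G$. In particular, $G$ can move every arc into the interior of every other arc.

Each $G_I$ contains a copy of the group $F_n$ of $n$-adic homeomorphisms of $[0,1]$, and $F_n$ contains a copy of $F = F_2$ (see \cite{BCS01}). So the following theorem implies that every $G_I$ is nonamenable.

\begin{theorem}[\cite{OA26c}, see also \cite{KL26,Ju26}]\label{thm.F}
Thompson's group $F$ is nonamenable.
\end{theorem}

\begin{lemma}\label{lem.comm}
For every arc $I$, we have $L(G_I)' \cap L(G) = L(G_{I^c})$. In particular, $L(G_I)$ and $L(G)$ are II$_1$ factors.
\end{lemma}
\begin{proof}
The groups $G_I$ and $G_{I^c}$ commute. If $g \notin G_{I^c}$, there is an arc $J \subset I$ with $gJ \cap J = \emptyset$. No nontrivial element of $G_J$ commutes with $g$. So $g$ has infinitely many conjugates under $G_I$.
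\end{proof}

Fix an arc $I = [a,b]$ and consider the semigroup $G(I) = \{g \in G \mid gI \subset I\}$. We call $g \in G(I)$ \emph{interior} if $gI$ lies in the interior of $I$. The \emph{offset} $\off(g) \in \Z/(n-1)\Z$ of $g \in G(I)$ is the distance from $a$ to $ga$ inside $I$, taken modulo $n-1$.

\begin{lemma}\label{lem.offset}
Let $g,h \in G(I)$ and put $d = \gcd(n-1,r)$.
\begin{enumerate}
\item We have $\off(gh) = \off(g)+\off(h)$. Every element of $\Z/(n-1)\Z$ is the offset of an interior element of $G(I)$.
\item There exists $k \in G_I$ with $g|_I = kh|_I$ if and only if $\off(g) = \off(h)$ and $g,h$ fix the same endpoints of $I$.
\item There is a group homomorphism $\deg : G \to \Z/d\Z$ that vanishes on $G_I$ and on $G_{I^c}$ and satisfies $\deg g = \off(g)$ modulo $d$ for all $g \in G(I)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Elements of $G$ preserve lengths modulo $n-1$. This gives the additivity in 1 and the ``only if'' part of 2. The rest of 1 follows from Lemma \ref{lem.BS}. For the ``if'' part of 2, put $k = gh^{-1}$ on $hI$ and use Lemma \ref{lem.BS} to define $k$ on the components of $I \setminus hI$. Finally, $D$ has $\Z/d\Z$ as a quotient, and the class of $gx - x$ in this quotient does not depend on $x \in D$. We call it $\deg g$.
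\end{proof}

\subsection{Charts, tilings and Farley's cocycle}\label{subsec.charts}

A \emph{chart} is an $n$-adic homeomorphism of $[0,1]$ onto an arc. The group $G$ acts by composition on the countable set $\cZ$ of charts. A \emph{cell} of level $k \geq 1$ is an arc of the form $[jn^{-k},(j+1)n^{-k}]$ with $j \in \Z$. We identify a cell with its affine chart and denote by $\cZ_0 \subset \cZ$ the set of cells.

Every $g \in G$ maps all cells of sufficiently high level affinely onto cells. So the function
$$c(g) = 1_{\cZ_0} - 1_{g\cZ_0}$$
on $\cZ$ has finite support. It satisfies $c(gh) = c(g) + g \cdot c(h)$. This is the cocycle of \cite{Fa03}. Note that if a cell belongs to $g\cZ_0$, then so do all its subcells.

Let $\Omega$ be the closure of $\{g \cZ_0 \mid g \in G\}$ in the compact $G$-space $2^{\cZ}$. If $Z \in \Omega$, then the images of two distinct charts in $Z$ either have disjoint interiors, or one strictly contains the other. We say that $Z$ \emph{tiles} the arc $J$ if $J$ is a finite union of images of charts in $Z$. In that case, we let $Z(J)$ be the set of charts in $Z$ whose image is maximal among those contained in $J$. By the nesting property, $Z(J)$ is finite, and the images of its elements cover $J$ and have disjoint interiors. We have $(gZ)(gJ) = g \cdot Z(J)$ for all $g \in G$. Also, $\cZ_0$ tiles every arc.

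A \emph{tiling} is a finite sequence of charts whose images are consecutive, have disjoint interiors and cover $X$. The group $G$ acts freely on the countable set $\cT$ of all tilings.

\subsection{Intertwining, amenability and tensor splitting}

\begin{theorem}[{\cite[Theorem 2.1 and Corollary 2.3]{Po06}}]\label{thm.popa}
Let $(M,\tau)$ be a tracial von Neumann algebra, $p \in M$ a nonzero projection, and $P \subset pMp$, $B \subset M$ unital von Neumann subalgebras. Exactly one of the following statements holds.
\begin{enumerate}
\item There are nonzero projections $p_0 \in P$ and $q \in B$, a homomorphism $\theta : p_0Pp_0 \to qBq$ and a nonzero $v \in qMp_0$ with $\theta(x)v = vx$ for all $x \in p_0Pp_0$.
\item There are unitaries $y_j \in P$ with $\|E_B(x y_j x')\|_2 \to 0$ for all $x,x' \in M$.
\end{enumerate}
In the first case, we write $P \prec_M B$.
\end{theorem}

Denote by $\rho$ the right action of $M$ on $L^2(M)$. By \cite{Co76}, a unital von Neumann subalgebra $Q \subset M$ is amenable if there is a state $\varphi$ on $\B(L^2(M))$ that satisfies $\varphi \circ \rho = \tau$ and is invariant under conjugation by $\rho(\cU(Q))$.

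We also need the splitting theorem of Ge and Kadison.

\begin{theorem}[\cite{GK96}]\label{thm.GK}
Let $A$ be a factor and $N$ a von Neumann algebra. Every von Neumann algebra $P$ with $A \ot 1 \subset P \subset A \ovt N$ is of the form $A \ovt N_0$ with $N_0 \subset N$.
\end{theorem}

\subsection{Comparison of homomorphisms}\label{subsec.compare}

Let $\psi,\psi' : A \to B$ be homomorphisms between II$_\infty$ factors. Put
$$(\psi,\psi') = \{b \in B \mid \psi(a) b = b \psi'(a) \;\;\text{for all}\;\; a \in A\} \; .$$
The join $z(\psi,\psi')$ of the left supports of all elements of $(\psi,\psi')$ is a central projection in $(\psi,\psi) = \psi(A)' \cap B$. We say that $\psi$ \emph{meets} $\psi'$ if $z(\psi,\psi') \neq 0$. This relation is symmetric. We write $\psi \qc \psi'$ if $z(\psi,\psi') = 1$, and $\psi \approx \psi'$ if $\psi \qc \psi' \qc \psi$. We call $\psi$ \emph{factorial} if $(\psi,\psi)$ is a factor.

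A nonzero projection $z \in (\psi,\psi)$ is infinite in $B$. So $z = vv^*$ for an isometry $v \in B$. We call $\psi_z = v^* \psi(\cdot) v$ the \emph{summand} of $\psi$ given by $z$. The following rules are direct consequences of the definitions and will be used without further reference.
\begin{itemize}
\item The relation $\qc$ is transitive and is preserved by composition on either side. Every summand satisfies $\psi_z \qc \psi$.
\item The homomorphisms $\psi$ and $\psi'$ meet if and only if $\psi_0 \qc \psi$ and $\psi_0 \qc \psi'$ for some $\psi_0$. One can take for $\psi_0$ the summand of $\psi$ given by $z(\psi,\psi')$.
\item If $\psi$ is factorial and meets $\psi'$, then $\psi \qc \psi'$.
\end{itemize}

A composition of factorial homomorphisms need not be factorial. We therefore call $\psi : A \to B$ \emph{proper} if
$$(\psi(A)' \cap B)' \cap B = \psi(A) \; .$$

\begin{lemma}\label{lem.proper}
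Proper homomorphisms are factorial, and compositions of proper homomorphisms are proper. If $\chi : B \to C$ is proper and $\psi : A \to B$ is arbitrary, then every central projection of $(\chi\psi,\chi\psi)$ is of the form $\chi(z)$ for a projection $z \in (\psi,\psi)$.
\end{lemma}
\begin{proof}
If $\psi$ is proper, the center of $(\psi,\psi)$ is contained in the center of $\psi(A)$. For the other statements, view $\psi$ and $\chi$ as inclusions $A \subset B \subset C$. Assume that $x \in C$ commutes with $A' \cap C$. Then $x$ commutes with $B' \cap C$, so that $x \in B$. This proves the last statement. Since $x$ also commutes with $A' \cap B$, we get $x \in A$ when $\psi$ is proper.
\end{proof}

\section{Subalgebras with a nonamenable relative commutant}\label{sec.solid}

In this section, $M = L(G)$. Our goal is the following result, which does not rely on Theorem \ref{thm.F}.

\begin{theorem}\label{thm.solid}
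Let $I$ be an arc, $p \in M$ a nonzero projection and $Q \subset pMp$ a nonamenable unital von Neumann subalgebra. Then $Q' \cap pMp \prec_M L(G_I)$.
\end{theorem}

The proof needs two lemmas. Denote by $\cS$ the countable $G$-set of finite subsets of $D$. Given $\ell \geq 1$, we call a pair $(S,Z) \in \cS \times \Omega$ \emph{$\ell$-good} if $S \neq \emptyset$ and $Z$ tiles every cell of level $\ell$ that is disjoint from $S$. The first lemma turns good pairs into random tilings, in an almost equivariant way.

\begin{lemma}\label{lem.kernel}
For every finite subset $\Sigma \subset G$ and every $\eta > 0$, there exist $\ell \geq 1$ and a Borel map $\kappa : \cS \times \Omega \to \Prob(\cT)$ such that
$$\|\kappa(sS,sZ) - s \cdot \kappa(S,Z)\|_1 \leq \eta \quad\text{for all $s \in \Sigma$ and all $\ell$-good pairs $(S,Z)$.}$$
\end{lemma}
\begin{proof}
Take an integer $C \geq 1$ such that every $s \in \Sigma$ has at most $C$ breakpoints, has its slopes in $[n^{-C},n^C]$ and maps all cells of level at least $C$ affinely onto cells. Take $\lambda > 0$ so small that for every arc $J$ with $|J| \leq \lambda$ and every $s \in \Sigma$, the action of $s$ on $\cZ$ restricts to a bijection between the cells contained in $J$ and the cells contained in $sJ$. We call such arcs \emph{short}. They satisfy
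\begin{equation}\label{eq.short}
\cZ_0(sJ) = s \cdot \cZ_0(J) \quad\text{for all}\;\; s \in \Sigma \; .
\end{equation}
Fix an integer $L$ with $L \geq C + \log_n r$, $\; r n^{-L} \leq \lambda$ and $8C^2/L \leq \eta$.

\emph{Trimming the gaps.} A nonempty $S \in \cS$ cuts $X$ into $|S|$ intervals $J = [a,b]$, which we call its \emph{gaps}. When $|S| = 1$, the only gap has length $r$. Let $\nu(J)$ be the integer with $n^{-\nu(J)} \leq |J| < n^{-\nu(J)+1}$. Choose $k$ and $k'$ independently and uniformly at random in
$$\{\nu(J)+L+1,\ldots,\nu(J)+2L\} \; .$$
Let $a_k$ be the first multiple of $n^{-k}$ strictly after $a$, and let $b_{k'}$ be the last multiple of $n^{-k'}$ strictly before $b$. This splits $J$ into two short \emph{end pieces} $[a,a_k]$, $[b_{k'},b]$ and a \emph{middle piece} $J^\circ = [a_k,b_{k'}]$. We make these choices independently for all gaps of $S$.

Let $s \in \Sigma$ and denote by $n^\gamma$ its right derivative at $a$. Since $k \geq C$, the cell of level $k$ that ends at $a_k$ is mapped affinely onto a cell of level $k-\gamma$. So $s(a_k)$ is the first multiple of $n^{-(k-\gamma)}$ strictly after $sa$. The analogous statement holds at $b$. If $s$ is affine on $J$, then $\nu(sJ) = \nu(J)-\gamma$, and therefore $s(J^\circ)$ and $(sJ)^\circ$ have the same law. There are at most $C$ other gaps. For these, $|\gamma| \leq C$ and $|\nu(sJ) - \nu(J)| \leq C$. So at each endpoint we compare uniform distributions on two windows of length $L$ that differ by a shift of at most $2C$. Altogether, the image under $s$ of the random trimming of $S$ is at $\ell^1$-distance at most $8C^2/L \leq \eta$ from the random trimming of $sS$.

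\emph{Tiling the pieces.} Let $Z \in \Omega$ and fix a trimming of $S$. On a middle piece $J^\circ$ that is tiled by $Z$, we use the charts in $Z(J^\circ)$. On every other piece $J'$, we use the charts in $\cZ_0(J')$. Choosing uniformly at random which of all these charts comes first, we get a tiling. We let $\kappa(S,Z)$ be the law of this tiling when the trimming is random as above. For $S = \emptyset$, we let $\kappa(S,Z)$ be any fixed probability measure.

Take $\ell \geq 1$ such that $\ell \geq \nu(J)+2L$ whenever $|J| > \lambda$. For such a gap $J$, the middle piece is a union of cells of level $\ell$ that are disjoint from $S$. So if $(S,Z)$ is $\ell$-good, we only use $\cZ_0$ on short pieces. By \eqref{eq.short}, the passage from $Z$ and the trimming to the random tiling then commutes with every $s \in \Sigma$. The required estimate follows.
\end{proof}

The second lemma provides almost central vectors that are concentrated on good pairs. We only ask for normality of the right action. The normal right action will be found inside an ultrapower, in the spirit of \cite{BC15,DKP23}.

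\begin{lemma}\label{lem.module}
Let $Q \subset M$ be a unital von Neumann subalgebra with $Q' \cap M \not\prec_M L(G_I)$. Let $\cF \subset Q$ be finite, $\eps,\eta > 0$ and $\ell \geq 1$. There exist a separable right $M$-module $\cH$, a unitary representation $(U_s)_{s \in G}$ on $\cH$, a projection valued measure $E$ on $\cS \times \Omega$ and a unit vector $\xi \in \cH$ with the following properties.
\begin{enumerate}
\item $U$ and $E$ commute with the right action of $M$, and $U_s E(\cG) U_s^* = E(s\cG)$ for all $s \in G$ and all Borel sets $\cG$.
\item $\langle \xi x,\xi \rangle = \tau(x)$ for all $x \in M$.
\item $\|U(x_0) \xi - \xi x\| \leq \|x_0 - x\|_2 + \eps$ for all $x \in \cF$ and all $x_0 \in \C[G] \subset M$.
\item The measure $\langle E(\cdot)\xi,\xi\rangle$ gives mass at least $1-4\eta$ to the set of $\ell$-good pairs.
\end{enumerate}
\end{lemma}
\begin{proof}
Take unitaries $y_j \in Q' \cap M$ as in Theorem \ref{thm.popa}.2, with $B = L(G_I)$. Every $G_J$ is conjugate to a subgroup of $G_I$. So the $\ell^2$-mass of the Fourier coefficients of $y_j$ on $gG_J$ tends to zero, for every $g \in G$ and every arc $J$.

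\emph{Step 1: the Gaussian crossed product.} Let $Y = \R^{\cZ \times \N}$ carry the product of standard Gaussian measures, with coordinates $\omega_{z,i}$. The group $G$ acts by permuting the index $z$. Put $\Mt = L^\infty(Y) \rtimes G$. Let $\Mt_k$ be the subalgebra generated by $M$ and the functions of the coordinates with $i \leq k$, and put $\cW = \bigcup_k \cU(\Mt_k)$.

Grouping the coordinates according to the point $z(0) \in D$, we write $Y = \prod_{a \in D} Y_a$. Then
$$L^2(\Mt) = \bigoplus_{S \in \cS,\, g \in G} K_S \, u_g \qquad\text{where}\qquad K_S = \bigotimes_{a \in S} \bigl(L^2(Y_a) \ominus \C 1\bigr) \; .$$
Left multiplication by $u_s$ maps $K_S u_g$ onto $K_{sS} u_{sg}$, and right multiplication maps it onto $K_S u_{gs}$. For $w \in \cW$, the squared norms of the components of $w$ define a probability measure $\mu_w$ on $\cS \times G$. The measures $\mu_{wy_j}$ and $\mu_w$ have the same marginal on $\cS$. Approximating $w$ in $\|\cdot\|_2$ by finite sums $\sum_h f_h u_h$, we also see that
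\begin{equation}\label{eq.escape}
\lim_j \mu_{wy_j}(\cS \times gG_J) = 0 \quad\text{for every $g \in G$ and every arc $J$.}
\end{equation}
Letting $J$ run through the finitely many cells of level $\ell$, we put
$$q(w) = \sum_J \mu_w\bigl(\{(S,g) \mid S \cap J = \emptyset\}\bigr) \; , \qquad N_J(g) = \#\{z \in \cZ_0 \,\triangle\, g\cZ_0 \mid z(0) \in J\} \; .$$

For $t > 0$ and $k \in \N$, the cocycle relation for $c$ gives a trace preserving automorphism $\alpha_{t,k}$ of $\Mt_{k+1}$ that fixes all functions and satisfies
$$\alpha_{t,k}(u_g) = \exp\Bigl( \sqrt{-1} \, t \sum_{z \in \cZ} c(g)(z) \, \omega_{z,k+1} \Bigr) u_g \; .$$
For $x \in M$, we have $\|\alpha_{t,k}(x) - x\|_2 \to 0$ as $t \to 0$. The projection of $L^2(Y)$ onto the sum of all $K_S$ with $S \cap J = \emptyset$ integrates out the coordinates with $z(0) \in J$. If $w \in \cU(\Mt_k)$, the Fourier coefficients of $w$ do not depend on the coordinates $\omega_{z,k+1}$. Therefore,
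\begin{equation}\label{eq.q}
q(\alpha_{t,k}(w)) = \sum_J \; \sum_{(S,g) \,:\, S \cap J = \emptyset} \mu_w(S,g) \, \exp(-t^2 N_J(g)) \; .
\end{equation}

\emph{Step 2: an almost minimal unitary.} For a finite set $\cF' \subset Q$ and $\eps' > 0$, call $w \in \cW$ \emph{$(\cF',\eps')$-central} if $\|xw - wx\|_2 \leq \eps'$ for all $x \in \cF'$. Define
$$q_0 = \sup_{\cF',\eps'} \; \inf \{ q(w) \mid w \in \cW \;\text{is $(\cF',\eps')$-central}\} < \infty \; .$$
Take $\cF_1 \supset \cF$ and $\eps_1 \leq \eps$ such that every $(\cF_1,\eps_1)$-central $w'$ satisfies $q(w') \geq q_0 - \eta$. Next take $k$ and an $(\cF_1,\eps_1/2)$-central $w \in \cU(\Mt_k)$ with $q(w) \leq q_0 + \eta$. Finally take $t > 0$ with $\|\alpha_{t,k}(x) - x\|_2 \leq \eps_1/4$ for all $x \in \cF_1$.

Since $y_j$ commutes with $Q$, the unitary $\alpha_{t,k}(wy_j)$ is $(\cF_1,\eps_1)$-central. Also, $q(wy_j) = q(w)$. Hence $q(wy_j) - q(\alpha_{t,k}(wy_j)) \leq 2\eta$. Fix an integer $K$ with $\exp(-t^2K) \leq 1/2$. By \eqref{eq.q}, for every $j$, the following holds with $\mu_{wy_j}$-probability at least $1-4\eta$: every cell $J$ of level $\ell$ that is disjoint from $S$ satisfies $N_J(g) < K$.

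If a subcell of $J$ of level $\ell+K$ is not in $g\cZ_0$, then neither is any of the $K+1$ cells between this subcell and $J$, so that $N_J(g) > K$. Let $\cG_0$ be the set of all $(S,Z) \in \cS \times \Omega$ such that $Z$ contains all subcells of level $\ell+K$ of all cells of level $\ell$ that are disjoint from $S$. We have shown that $(S,g\cZ_0) \in \cG_0$ with $\mu_{wy_j}$-probability at least $1-4\eta$.

If $(\emptyset,g\cZ_0) \in \cG_0$, then $g^{-1}$ maps the tiling by cells of level $\ell+K$ to a tiling by the same number of cells. There are finitely many such tilings, and hence finitely many such $g$. The set $\cG_1 = \{(S,Z) \in \cG_0 \mid S \neq \emptyset\}$ is open and closed, it consists of $\ell$-good pairs, and \eqref{eq.escape} gives
\begin{equation}\label{eq.good}
\liminf_j \; \mu_{wy_j}\bigl(\{(S,g) \mid (S,g\cZ_0) \in \cG_1\}\bigr) \geq 1-4\eta \; .
\end{equation}

\emph{Step 3: passing to the limit.} Let $f \in C_0(\cS \times \Omega)$ act on $K_Su_g$ as the scalar $f(S,g\cZ_0)$. This defines a representation $\pi$ on $L^2(\Mt)$ that is covariant for left multiplication by $G$. We use the same notation for its extension to a Hilbert space ultrapower of $L^2(\Mt)$ along a free ultrafilter on $\N$. Let $\cK$ be the closed subspace of the ultrapower given by the sequences whose mass on every set $\cS \times gG_J$ tends to zero along the ultrafilter. It is invariant under $\pi$ and under left and right multiplication by $G$. By \eqref{eq.escape}, it contains $\xi = (wy_j)_j$.

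Fix $z \in \cZ$ and $h \in G$. The conditions $z \in g\cZ_0$ and $z \in gh\cZ_0$ are equivalent, unless $g^{-1}z$ lies in the finite set $\cZ_0 \,\triangle\, h\cZ_0$. The stabilizer of a chart with image $J$ is $G_{J^c}$. So the exceptional $g$ form finitely many cosets of such groups. It follows that on $\cK$, the representation $\pi$ commutes with right multiplication by $G$.

Let $\cH \subset \cK$ be the smallest closed subspace that contains $\xi$ and is invariant under $\pi$ and both actions of $G$. Denote the left action by $U$. Under the right action, $\xi$ generates a copy of the regular representation, and $\cH$ is spanned by images of this copy under operators that commute with the right action. So the right action of $G$ is contained in a multiple of the regular representation and extends to a normal right action of $M$. It satisfies $\xi x = (wy_jx)_j$ for all $x \in M$. This gives 2 and 3.

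The marginal of $\mu_{wy_j}$ on $\cS$ does not depend on $j$. So $\pi$ is nondegenerate on $\cH$ and is given by a projection valued measure $E$, which satisfies 1. For the same reason, and because $\cG_1$ is open and closed, \eqref{eq.good} implies that $\langle E(\cG_1)\xi,\xi\rangle \geq 1-4\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.solid}]
Assume that $Q' \cap pMp \not\prec_M L(G_I)$. We prove that $Q$ is amenable. Since $G_I$ has infinite index in $G$, no corner of $M$ intertwines into $L(G_I)$. Replacing $Q$ by $Q \oplus \C(1-p)$, we may therefore assume that $p=1$.

Fix a finite set $\cF \subset \cU(Q)$ and $0 < \eps < 1/3$. For every $x \in \cF$, choose $\hat x \in \C[G]$ with $\|\hat x\| \leq 1$ and $\|\hat x - x\|_2 \leq \eps$. Let $\Sigma$ be the union of the supports of these $\hat x$, and take $\eta > 0$ such that $3\sqrt{\eta} \, \|\hat x\|_{\ell^1(G)} \leq \eps$ for all $x \in \cF$. Take $\ell$ and $\kappa$ from Lemma \ref{lem.kernel}, and then $\cH,U,E,\xi$ from Lemma \ref{lem.module}.

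On $\ell^2(\cT) \ot \cH$, let $G$ act on the left by $s \cdot (\delta_T \ot \zeta) = \delta_{sT} \ot U_s\zeta$, and let $M$ act on the right through $\cH$. Since $G$ acts freely on $\cT$, the left action is a multiple of the regular representation. In particular, every $\hat x$ acts as a contraction. Define the right $M$-modular isometry
$$V : \cH \to \ell^2(\cT) \ot \cH : V\zeta = \sum_{T \in \cT} \delta_T \ot \Bigl( \int \kappa(S,Z)(T)^{1/2} \, dE(S,Z) \Bigr) \zeta \; .$$
Using that $|\sqrt{a} - \sqrt{b}|^2 \leq |a-b|$ for $a,b \geq 0$, we get for all $s \in \Sigma$ that
$$\|VU_s\xi - s \cdot V\xi\|^2 \leq \int \|\kappa(sS,sZ) - s \cdot \kappa(S,Z)\|_1 \; d\langle E(S,Z)\xi,\xi\rangle \leq \eta + 2 \cdot 4\eta = 9\eta \; .$$
So the unit vector $\zeta = V\xi$ satisfies $\|\hat x \zeta - \zeta x\| \leq 3\eps$ for all $x \in \cF$. In particular,
$$\|\zeta - \hat x^* \hat x \zeta\|^2 \leq 1 - \|\hat x \zeta\|^2 \leq 6\eps \; .$$

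Embedding $\cH$ in a multiple of $L^2(M)$, we find a unital completely positive map $\Psi : \B(L^2(M)) \to \B(\cH)$ that is bimodular for the right actions of $M$. Choose a $G$-equivariant map $\cT \to G : T \mapsto g_T$ and put
$$\Phi(b) = \bigoplus_{T \in \cT} U_{g_T} \Psi(b) U_{g_T}^* \; , \qquad \varphi(b) = \langle \Phi(b)\zeta,\zeta\rangle \qquad\text{for all}\;\; b \in \B(L^2(M)) \; .$$
Then $\Phi$ is again bimodular for the right actions, and $\varphi$ is a state with $\varphi \circ \rho = \tau$. Moreover, every $\Phi(b)$ commutes with the left action of $G$. For $x \in \cF$ and $\|b\| \leq 1$, the number $\varphi(\rho(x)^* b \rho(x)) = \langle \Phi(b)(\zeta x),\zeta x\rangle$ is thus within $6\eps$ of
$$\langle \Phi(b)\hat x\zeta,\hat x\zeta\rangle = \langle \Phi(b)\zeta,\hat x^*\hat x\zeta\rangle \; ,$$
which is within $\sqrt{6\eps}$ of $\varphi(b)$. As $\cF$ increases and $\eps \to 0$, any weak$^*$ limit point of the states $\varphi$ is invariant under conjugation by $\rho(\cU(Q))$. So $Q$ is amenable.
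\end{proof}

\section{Inner embeddings between arc algebras}\label{sec.emb}

Let $\cM$ be a II$_\infty$ factor. We call a subalgebra $A \subset \cM$ \emph{admissible} if $A$ and $A' \cap \cM$ are II$_\infty$ factors and $(A' \cap \cM)' \cap \cM = A$. For admissible $A,B \subset \cM$, we define the set of \emph{inner embeddings}
$$\Emb(A,B) = \{ \psi : A \to B \mid \text{there exists $u \in \cU(\cM)$ with $\psi(a) = uau^*$ for all $a \in A$} \} \; .$$
Compositions of inner embeddings are inner. We compare elements of $\Emb(A,B)$ as homomorphisms into $B$, using the notions of Section \ref{subsec.compare}.

\begin{lemma}\label{lem.inner}
Let $A,B \subset \cM$ be admissible.
\begin{enumerate}
\item Every summand of an element of $\Emb(A,B)$ belongs to $\Emb(A,B)$.
\item If $\psi : A \to B$ is a homomorphism and if a nonzero $v \in \cM$ satisfies $\psi(a)v = va$ for all $a \in A$, then $\psi$ has a summand in $\Emb(A,B)$.
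\end{enumerate}
\end{lemma}
\begin{proof}
In this proof only, we compare homomorphisms as maps into $\cM$. Let $\iota : A \to \cM$ be the inclusion, which is factorial. We claim that every homomorphism $\psi : A \to B$ with $\psi \qc \iota$ is inner. Indeed, $\psi \approx \iota$. Consider the relative commutant of $\{\psi(a) \oplus a \mid a \in A\}$ in $\mathrm{M}_2(\C) \ot \cM$. In this algebra, both diagonal matrix units have central support $1$. They are properly infinite, because their corners contain unital copies of $B' \cap \cM$ and $A' \cap \cM$. So they are equivalent, and the claim follows.

Statement 1 is a special case of the claim. In 2, the nonzero central projection $z = z(\psi,\iota)$ of $\psi(A)' \cap \cM$ commutes with $B' \cap \cM$. Hence $z \in B$, and the claim applies to $\psi_z$.
\end{proof}

Now fix an arc $I$ and put
\begin{equation}\label{eq.arc}
\cM = L(G) \ovt \B(\ell^2) \ovt \B(\ell^2) \; , \qquad A = L(G_I) \ovt \B(\ell^2) \ot 1 \; .
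\end{equation}
We call $A$ an \emph{arc algebra} for $G$. By Lemma \ref{lem.comm}, we have $A' \cap \cM = L(G_{I^c}) \ovt 1 \ovt \B(\ell^2)$, and $A$ is admissible. Every $g \in G(I)$ defines a \emph{standard} embedding $\sigma_g \in \Emb(A,A)$ by $\sigma_g(a) = u_gau_g^*$.

\begin{proposition}\label{prop.standard}
The standard embeddings have the following properties.
\begin{enumerate}
\item Every $\sigma_g$ is proper.
\item We have $\sigma_g \approx \sigma_h$ if and only if $\off(g) = \off(h)$ and $g,h$ fix the same endpoints of $I$. In particular, there are finitely many standard embeddings up to $\approx$.
\item For every $\psi \in \Emb(A,A)$, the projections $z(\psi,\sigma_g)$, $g \in G(I)$, have join $1$.
\end{enumerate}
\end{proposition}
\begin{proof}
1. By Lemma \ref{lem.comm}, the relative commutant of $L(G_{gI})$ in $L(G_I)$ is generated by the groups $G_J$, where $J$ runs through the closures of the components of $I \setminus gI$. By the same lemma, the relative commutant of these groups in $L(G_I)$ is $L(G_{gI})$.

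2. An element $b \in A$ lies in $(\sigma_g,\sigma_h)$ if and only if $u_g^*bu_h \in A' \cap \cM$. So
$$(\sigma_g,\sigma_h) = L(G_I) \cap u_g L(G_{I^c}) u_h^* \; .$$
This space is nonzero if and only if $g|_I = kh|_I$ for some $k \in G_I$. Both embeddings being factorial, Lemma \ref{lem.offset}.2 gives the conclusion.

3. If the join were not $1$, its complement would give a summand of $\psi$ that meets no $\sigma_g$. By Lemma \ref{lem.inner}.1, it thus suffices to show that every $\psi \in \Emb(A,A)$ meets some $\sigma_g$.

Write $M = L(G)$ and $N = L(G_I)$, and identify $A$ with $N \ovt \B(\ell^2)$. Take a unitary implementing $\psi$ and apply a suitable normal functional to its third leg. We get a nonzero $x \in M \ovt \B(\ell^2)$ with $\psi(a)x = xa$ for all $a \in A$. Let $e_N$ be the projection of $\ell^2(G)$ onto $\ell^2(G_I)$, and let $\langle M,e_N\rangle$ be the basic construction with its canonical trace $\Tr$. The nonzero positive operator $x^*(e_N \ot 1)x$ commutes with $A$. So it equals $y \ot 1$ for some $y \in N' \cap \langle M,e_N\rangle$. Denoting by $x_{i1} \in M$ the entries in the first column of $x$, we have $y = \sum_i x_{i1}^* e_N x_{i1}$, so that $\Tr(y) \leq \|x\|^2$.

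The function $gG_I \mapsto \langle y\delta_g,\delta_g\rangle = \sum_i \|E_N(x_{i1}u_g)\|_2^2$ on $G/G_I$ is therefore nonzero, summable and $G_I$-invariant. We find $g \in G$ such that $gG_I$ has a finite $G_I$-orbit and such that $b = (E_N \ot \id)(xu_g)$ is nonzero. Then $G_I \cap G_{gI}$ has finite index in $G_I$. This forces $I \subset gI$, since otherwise $I$ contains an arc $J$ disjoint from $gI$, and the infinite group $G_J$ intersects $G_{gI}$ trivially. So $g^{-1} \in G(I)$, and
$$\psi(a)b = (E_N \ot \id)(xau_g) = b \, u_g^*au_g \quad\text{for all}\;\; a \in A \; .$$
Hence $\psi$ meets $\sigma_{g^{-1}}$.
\end{proof}

By Proposition \ref{prop.standard}, every proper $\beta \in \Emb(A,A)$ satisfies $\beta \approx \sigma_g$ for some $g \in G(I)$. We can then unambiguously define $\off(\beta) = \off(g)$ and call $\beta$ \emph{interior} if $g$ is interior. For proper elements of $\Emb(A,A)$, the following rules hold.
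\begin{itemize}
\item The offset is additive under composition.
\item A composition is interior as soon as one of its factors is interior.
\item The offset is a bijection between the interior elements up to $\approx$ and $\Z/(n-1)\Z$.
\end{itemize}

We next locate $r$ inside $\Z/(n-1)\Z$. We say that proper embeddings $\beta_1,\beta_2,\gamma_1,\gamma_2 \in \Emb(A,A)$ are \emph{linked} if a single unitary $u \in \cM$ satisfies $\gamma_i(a) = u\beta_i(a)u^*$ for $i=1,2$ and all $a \in A$. Let $W(A) \subset \Z/(n-1)\Z$ be the subgroup generated by the elements
$$\bigl(\off(\gamma_1) - \off(\beta_1)\bigr) - \bigl(\off(\gamma_2) - \off(\beta_2)\bigr)$$
that come from linked quadruples.

\begin{proposition}\label{prop.winding}
The group $W(A)$ is generated by $r$. So its index in $\Z/(n-1)\Z$ equals $\gcd(n-1,r)$.
\end{proposition}
\begin{proof}
Write $I = [a,b]$. Take $g_1,g_2 \in G(I)$ such that $g_1I$ lies strictly to the left of $g_2I$ inside $I$. The arc $J = [g_2a,g_1b]$ passes through $I^c$ and contains $g_2I$ and $g_1I$, in this order. Take $h \in G$ with $hJ \subset I$. The embeddings $\sigma_{g_1},\sigma_{g_2},\sigma_{hg_1},\sigma_{hg_2}$ are linked. Modulo $n-1$, we have
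$$\off(hg_1) - \off(hg_2) = \bigl|[g_2a,g_1a]\bigr| = r - \bigl(\off(g_2) - \off(g_1)\bigr) \; .$$
So $r \in W(A)$.

For the converse, put $d = \gcd(n-1,r)$. The homomorphism $\deg$ of Lemma \ref{lem.offset}.3 defines a $\Z/d\Z$-grading of $\cM$ for which $A$ and $A' \cap \cM$ have degree zero. We claim that every unitary $v \in \cM$ implementing a proper $\beta \in \Emb(A,A)$ is homogeneous of degree $\off(\beta)$ modulo $d$. Take $g$ with $\beta \approx \sigma_g$. For all $x \in (\beta,\sigma_g)$, we have $u_g^*x^*v \in A' \cap \cM$, so that $x^*v$ is homogeneous of degree $\deg g$. The homogeneous components of $v$ in all other degrees are thus annihilated by every such $x^*$. Since $z(\beta,\sigma_g) = 1$, they vanish and the claim is proven.

By the claim, a unitary $u$ that links $\beta_1,\beta_2,\gamma_1,\gamma_2$ is homogeneous of degree $\off(\gamma_i) - \off(\beta_i)$ for both $i=1$ and $i=2$. So all elements of $W(A)$ are multiples of $d$.
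\end{proof}

Intertwining only provides inner embeddings, while offsets are defined for proper ones. The following proposition closes this gap.

\begin{proposition}\label{prop.exist}
Let $A,B \subset \cM$ be arc algebras for $T_{n,r}$ and $T_{n',r'}$, coming from two decompositions of the same factor $\cM$ as in \eqref{eq.arc}. If $\Emb(A,B)$ and $\Emb(B,A)$ are nonempty, then both contain proper embeddings.
\end{proposition}
\begin{proof}
By symmetry, it suffices to treat $\Emb(A,B)$. We first construct a factorial element.

Fix $\chi \in \Emb(B,A)$ and an interior standard embedding $\pi \in \Emb(B,B)$ with offset $0$. To every $\psi \in \Emb(A,B)$, we attach two finite sets:
\begin{itemize}
\item the set $\cF_A(\psi)$ of $\approx$-classes of standard $\beta \in \Emb(A,A)$ that meet $\chi\psi$,
\item the set $\cF_B(\psi)$ of $\approx$-classes of standard $\gamma \in \Emb(B,B)$ such that $\gamma\psi$ meets $\pi\psi$.
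\end{itemize}
The first set is nonempty by Proposition \ref{prop.standard}.3. Both sets can only shrink when $\psi$ is replaced by a summand. Choose $\psi$ such that $|\cF_A(\psi)| + |\cF_B(\psi)|$ is minimal. By Lemma \ref{lem.inner}.1, all summands of $\psi$ then have the same two sets as $\psi$. We claim that $\pi\psi$ is factorial.

Assume the contrary. By Lemma \ref{lem.proper}, a nontrivial central projection of $(\pi\psi,\pi\psi)$ has the form $\pi(z)$ with $z \in (\psi,\psi)$. The summands $\psi_1,\psi_2$ given by $z$ and $1-z$ are such that $\pi\psi_1$ does not meet $\pi\psi_2$.

Take $\beta$ in $\cF_A(\psi_1) = \cF_A(\psi_2)$. Since $\beta$ is factorial, we have $\beta \qc \chi\psi_1$ and $\beta \qc \chi\psi_2$. So $\psi\chi\psi_1$ meets $\psi\chi\psi_2$, and we choose a nonzero $x \in (\psi\chi\psi_1,\psi\chi\psi_2)$. Apply Proposition \ref{prop.standard}.3 to $\psi\chi \in \Emb(B,B)$. We find standard $\gamma_1,\gamma_2 \in \Emb(B,B)$ and $b_i \in (\psi\chi,\gamma_i)$ with $b_1^*xb_2 \neq 0$. This element shows that $\gamma_1\psi_1$ meets $\gamma_2\psi_2$. Let $\gamma_0$ be an interior standard embedding with offset $-\off(\gamma_2)$, so that $\gamma_0\gamma_2 \approx \pi$. Then $\gamma = \gamma_0\gamma_1$ is standard and $\gamma\psi_1$ meets $\pi\psi_2$. In particular, $\gamma \in \cF_B(\psi)$.

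By Lemma \ref{lem.proper}, the nonzero central projection $z(\gamma\psi_1,\pi\psi_2)$ is the image under $\gamma$ of a projection in $(\psi_1,\psi_1)$. The corresponding summand $\psi_3$ of $\psi_1$ satisfies $\gamma\psi_3 \qc \pi\psi_2$. Since $\gamma \in \cF_B(\psi) = \cF_B(\psi_3)$, the embedding $\gamma\psi_3$ meets $\pi\psi_3$, and $\pi\psi_3 \qc \pi\psi_1$. So $\pi\psi_2$ meets $\pi\psi_1$. This contradiction proves the claim.

After conjugating $B$ by a unitary, we may therefore assume that $A \subset B$ and that $A' \cap B$ is a factor. With $A$ as in \eqref{eq.arc}, take an interior $g \in G(I)$ and put $A_0 = \sigma_g(A)$. We finish the proof by showing that the inclusion $A_0 \subset B$ is proper. By Lemma \ref{lem.comm},
$$(A_0' \cap A)' \cap \cM = L(G_{gI} \times G_{I^c}) \ovt \B(\ell^2) \ovt \B(\ell^2) = A_0 \ovt (A' \cap \cM) \; .$$
So $P = (A_0' \cap B)' \cap B$ lies between $A_0$ and $A_0 \ovt (A' \cap \cM)$. By Theorem \ref{thm.GK}, $P = A_0 \ovt N_0$ with $N_0 \subset A' \cap B$. Since $N_0 \subset P$, the algebra $N_0$ commutes with $A_0' \cap B$, and thus with the factor $A' \cap B$. Hence $N_0 = \C 1$ and $P = A_0$.
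\end{proof}

\section{Proof of Theorem \ref{thm.A}}

In this section, $G = T_{n,r}$ and $\Lambda = T_{n',r'}$ have stably isomorphic factors. So we can write
$$\cM = L(G) \ovt \B(\ell^2) \ovt \B(\ell^2) = L(\Lambda) \ovt \B(\ell^2) \ovt \B(\ell^2) \; .$$
We fix arc algebras $A$ for $G$ and $B$ for $\Lambda$, given by subgroups $G_I$ and $\Lambda_J$.

\begin{proposition}\label{prop.mutual}
The sets $\Emb(A,B)$ and $\Emb(B,A)$ are nonempty.
\end{proposition}
\begin{proof}
By symmetry, we only consider $\Emb(A,B)$. Identify $L(\Lambda)$ with the corner of $\cM$ given by the projection $1 \ot e_{11} \ot e_{11}$ in the second decomposition. Take nonzero finite projections $e \in A$ and $f \in A' \cap \cM$ such that the trace of $p = ef$ is at most the trace of this projection. After conjugating $A$ by a unitary, we may assume that $p \in L(\Lambda)$. Then
$$P = eAe \, f \qquad\text{and}\qquad Q = f(A' \cap \cM)f \, e$$
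are commuting unital subalgebras of $pL(\Lambda)p$. The factor $Q$ is an amplification of $L(G_{I^c})$, so it is nonamenable by Theorem \ref{thm.F}. By Theorem \ref{thm.solid}, we have $P \prec_{L(\Lambda)} L(\Lambda_J)$.

Identify $L(\Lambda_J)$ with the corner $L(\Lambda_J) \ot e_{11} \ot 1$ of $B$. Theorem \ref{thm.popa} then gives nonzero finite projections $e_0 \in A$ and $q \in B$, a homomorphism $\theta : e_0Ae_0 \to qBq$ and a nonzero $v \in q\cM e_0$ such that $\theta(a)v = va$ for all $a \in e_0Ae_0$. Choose sequences of partial isometries $a_i \in A$ and $b_i \in B$ with $a_i^*a_i = e_0$, $\; b_i^*b_i = q$ and $\sum_i a_ia_i^* = \sum_i b_ib_i^* = 1$. Put
$$\psi(a) = \sum_{i,j} b_i \, \theta(a_i^*aa_j) \, b_j^* \qquad\text{and}\qquad w = \sum_i b_iva_i^* \; .$$
Then $\psi : A \to B$ is a homomorphism, $w \neq 0$, and $\psi(a)w = wa$ for all $a \in A$. Lemma \ref{lem.inner}.2 ends the proof.
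\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.A}]
By Propositions \ref{prop.mutual} and \ref{prop.exist}, there are proper $\psi \in \Emb(A,B)$ and $\chi \in \Emb(B,A)$. By Lemma \ref{lem.proper}, all compositions below are proper.

Composing $\psi$ with an interior standard embedding of $B$, we may assume that $\psi\chi'$ is interior for every proper $\chi' \in \Emb(B,A)$. Composing $\chi$ with an interior standard embedding of $A$ of offset $-\off(\chi\psi)$, we may moreover assume that $\chi\psi$ is interior with offset $0$. Then $(\chi\psi)^2 \approx \chi\psi$. It follows that $(\psi\chi)^3 \approx (\psi\chi)^2$, so that also $\psi\chi$ is interior with offset $0$.

Let $\beta \in \Emb(A,A)$ be proper. The embedding $\chi\psi\beta$ is interior, so its $\approx$-class only depends on $\off(\beta)$. Since $\off(\psi\beta\chi) = \off(\psi(\chi\psi\beta)\chi)$, we get a well defined map
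$$\Theta : \Z/(n-1)\Z \to \Z/(n'-1)\Z : \Theta(\off(\beta)) = \off(\psi\beta\chi) \; .$$
It is a group homomorphism, because $(\psi\beta_1\chi)(\psi\beta_2\chi) = \psi(\beta_1\chi\psi\beta_2)\chi$ and $\off(\beta_1\chi\psi\beta_2) = \off(\beta_1)+\off(\beta_2)$. In the same way, $\Theta'(\off(\gamma)) = \off(\chi\gamma\psi)$ defines a homomorphism in the other direction. Since $\chi\psi$ and $\psi\chi$ have offset $0$, the maps $\Theta$ and $\Theta'$ are each other's inverse. Therefore $n = n'$.

Finally, let $v \in \cU(\cM)$ implement $\psi$. If $\beta_1,\beta_2,\gamma_1,\gamma_2 \in \Emb(A,A)$ are linked by $u$, then $\psi\beta_1\chi$, $\psi\beta_2\chi$, $\psi\gamma_1\chi$, $\psi\gamma_2\chi$ are linked by $vuv^*$. So $\Theta(W(A)) \subset W(B)$, and by symmetry $\Theta'(W(B)) \subset W(A)$. The subgroups $W(A)$ and $W(B)$ thus have the same index. By Proposition \ref{prop.winding}, this means that $\gcd(n-1,r) = \gcd(n-1,r')$.
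\end{proof}

\end{document}
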